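\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{hyp}[Th]{Hypothesis}
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[Th]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\bX}{\mathbf X}
\newcommand{\bv}{\mathbf v}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}

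\title[Localization for two-dimensional band matrices]{Localization of the eigenvectors of two-dimensional random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bX$ be a real symmetric $N\times N$ random band matrix indexed by a two-dimensional torus, with band width $W$. We prove that, however large $W$ is, all eigenvectors of $\bX$ are exponentially localized, in the bulk and at the edges, on a length $\xi$ which does not depend on $N$. The proof is quantitative. It gives $\xi\le \exp(W^C)$ when the diagonal entries have a smooth density with polynomial tails, of arbitrarily high order, and $\xi\le\exp(\exp(W^C))$ when all entries are Gaussian. These bounds should be compared with the conjecture that $\log\xi$ is of order $W^2$. The main step is a non-perturbative form of weak localization: in dimension two, the conductivity drops by a polynomial amount each time it is transported to a larger length scale.
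\end{abstract}

\maketitle

\section{Introduction}

A random band matrix is indexed by a box of $\Z^d$, and its entries are independent and vanish between sites at distance larger than $W$. The central question about these matrices is the size of the \emph{localization length} $\xi$ of their eigenvectors. The scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} and the computations of Fyodorov and Mirlin \cite{FM} lead to the following picture in the bulk: $\xi\asymp W^2$ if $d=1$, $\log\xi\asymp W^2$ for real matrices if $d=2$, and $\xi=\infty$ for large $W$ if $d\ge3$.

Benaych-Georges and P\'ech\'e \cite{BGP} gave a lower bound valid in every geometry: eigenvectors near the edges occupy at least as many sites as there are entries in a row, up to a factor $\log N$. For $d=1$, the first polynomial upper bound on $\xi$ is due to Schenker \cite{Schenker}, and the exponent $2$ is now established by Yau and Yin \cite{YY}, Erd\H os and Riabov \cite{ER} and Drogin \cite{Drogin}. For $d=2$ and complex Gaussian block matrices, Dubova, Yang, Yau and Yin \cite{DYYY} proved that $\xi$ exceeds any power of $W$, and Lai and Yang \cite{LY} that $\xi\ge\exp(W^{1-\eps})$.

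As for upper bounds in dimension two, localization was known in perturbative regimes, such as weakly coupled blocks \cite{PSSS}. To our knowledge, it was not known whether $\xi$ is finite in the bulk for large $W$. The closest result concerns another model. A recent preprint of OpenAI \cite{OAI} proves pure point spectrum for the planar nearest-neighbour Anderson model with uniform potentials, at every disorder. As noted in \cite{LY}, it gives no quantitative bound on the localization length.

We prove that $\xi$ is finite for two-dimensional real band matrices, for all $W$ and all energies, and we bound it in terms of $W$. When the diagonal entries have polynomial tails, the bound has the conjectured form, the exponential of a power of $W$, although with a larger power.

The framework is the same as in \cite{OAI}. One adds absorption to the matrix and views the squared entries of the resulting scattering matrix as the conductances of a network. The Dirichlet energy of this network decreases on average when absorption is traded for a real Cauchy variable (see \cite{FSPB} for the relation with B\"uttiker's voltage probes). One then shows that the conductivity is bounded, that it tends to zero, and that this implies localization. The use of rare configurations to imitate Cauchy tails also appears in \cite{OAI}. We use no result of that paper, and each of the three steps is carried out differently here.
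\begin{itemize}
\item The Cauchy variables are compensated by an explicit small change of the law of the diagonal. For Gaussian entries, it comes from the freedom to rescale a row of $\bX$.
\item The conductivity is shown to decay at a polynomial rate. The absorption is removed along Brownian paths, in an adaptive order which leaves boundedly many absorbers per square at each scale. A hypocoercive estimate, in the spirit of \cite{Villani}, then forces a definite loss.
\item Small conductivity is turned into decay of the Green function by averaging over the parameter of one auxiliary absorber.
\end{itemize}

Section \ref{s:main} contains the statements. In Section \ref{s:proof}, they are deduced from two auxiliary theorems, which are proved in Sections \ref{s:cond} and \ref{s:comp}. Some standard estimates are collected in the appendix.

\smallskip
\noindent{\bf Notation.} The constants $c,C>0$ depend only on the laws of the entries, and never on $W$ or $N$. We write $|x|$ for the Euclidean norm, $\D(x,s)$ for the set of sites at distance at most $s$ from $x$, and $\C_+$ for the open upper half-plane. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$.

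\section{Main results}\label{s:main}

Let $W\ge2$ be an integer. Let $\sim$ be a symmetric relation on $\Z^2$, invariant under the translations of $W\Z^2$, such that $x\sim y$ implies $0<|x-y|\le W$. Let $n>2W$ be a multiple of $W$ and set $N=n^2$.

\begin{hyp}\label{h1}
The matrix $\bX=(X_{xy})$ is real symmetric, indexed by $(\Z/n\Z)^2$, with independent entries up to symmetry. For $x\sim y$, the $X_{xy}$ have a common law, with mean zero, variance one and a finite moment of order $100$. The other off-diagonal entries vanish. The diagonal entries have a common density $f_0$ of class $C^3$, with $|f_0^{(j)}(v)|\le C/(1+v^2)$ for $0\le j\le 3$.
\end{hyp}

\begin{hyp}\label{h2}
For some $\kappa>0$, one of the following holds.
\begin{itemize}
\item[(P)] $f_0(v)\ge c(1+|v|)^{-\kappa}$ for all $v$.
\item[(G)] $f_0(v)\ge c\exp(-|v|^\kappa)$ for all $v$, and the off-diagonal law has a density $f$ such that $f(sv)\le Cf(v)$ for all $s\ge1$ and $v\in\R$.
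\end{itemize}
\end{hyp}

This covers cyclic band matrices, block band matrices and all periodic sparse patterns. Gaussian matrices satisfy (G). Matrices whose entries all have a normalized Student law with more than $100$ degrees of freedom satisfy (P). Under (P), the off-diagonal entries may also be Gaussian or Bernoulli.

The spectrum of $\bX$ is almost surely simple, because the discriminant is a nonzero polynomial in the diagonal entries. Let $\bv_1,\ldots,\bv_N$ be the normalized eigenvectors. Here is our main result.

\begin{Th}\label{main}
Under Hypotheses \ref{h1} and \ref{h2}, there is a constant $C$ such that, for all $W$, $N$ and all sites $x,y$,
\begin{equation}\label{corr}
\E\sum_{i=1}^N|\bv_i(x)|\,|\bv_i(y)|\le 3e^{-|x-y|/\xi},\qquad
\xi=\begin{cases}\exp(W^C)&\text{under {\rm(P)}},\\ \exp(\exp(W^C))&\text{under {\rm(G)}}.\end{cases}
\end{equation}
\end{Th}

Following \cite{ESY,BGP}, call a unit vector \emph{$(L,\alpha)$-localized} if some set of at most $L$ sites carries all of its squared norm but $\alpha$.

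\begin{cor}\label{cor}
Suppose Hypotheses \ref{h1} and \ref{h2}.
\begin{itemize}
\item[(i)] With probability at least $1-3/N$, all eigenvectors of $\bX$ are $(C\xi^2\log^2N,1/N)$-localized. In particular, they all live on $N^{o(1)}$ sites if $W\le(\log N)^c$ under {\rm(P)}, or if $W\le(\log\log N)^c$ under {\rm(G)}.
\item[(ii)] For every $W$, the corresponding operator on $\ell^2(\Z^2)$ almost surely has pure point spectrum, and $\E\sup_t|(e^{it\bX})_{xy}|\le3e^{-|x-y|/\xi}$.
\end{itemize}
\end{cor}

\begin{rmk}
The transition is expected at $W\asymp\sqrt{\log N}$. We do not obtain this exponent, and for Gaussian entries our bound has one exponential too many. That loss comes only from Theorem \ref{comp} below. The symmetry of the scattering matrix is essential in \eqref{der}, so the proof does not apply to complex Hermitian matrices.
\end{rmk}

\section{Proof of Theorem \ref{main}}\label{s:proof}

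From now on, \emph{$A$ denotes a quantity which is at most $W^C$ under {\rm(P)}, and at most $\exp(W^C)$ under {\rm(G)}}. It may change from line to line. We have to prove \eqref{corr} with $\xi\le e^A$.

\subsection{Absorption and conductivity}

Realize the entries on all of $\Z^2$ and fix $E\in\R$. Except in Sections \ref{ss:fm} and \ref{ss:end}, we suppose that $|E|\le W^{C_0}$, where $C_0$ is a constant found in Section \ref{ss:fm} by an independent argument. Set $V_x=E-X_{xx}$ and $b_x=(X_{xy})_{y\sim x}$, and let $\mu$ be the density of $V_x$.

Let $\La\subset\Z^2$ be finite and let $\Ga=\diag(\Ga_x)\ge0$. A site is \emph{absorbing} if $\Ga_x>0$. Define
\[
z_x=V_x+i\Ga_x,\quad G=(\bX_\La-E-i\Ga)^{-1},\quad S=1+2i\Ga^{1/2}G\Ga^{1/2},\quad P_{ab}=|S_{ab}|^2 .
\]
A vector in the kernel of $\bX_\La-E-i\Ga$ vanishes at the absorbing sites. So $G$ exists almost surely, for all values in $\C_+$ of the $z_x$ at these sites. Since $\im G=G\Ga G^*$, the symmetric matrix $S$ is unitary, and $\|\Ga^{1/2}G\Ga^{1/2}\|\le1$. The matrix $S$ is invariant under the \emph{scalings}
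\begin{equation}\label{scal}
(b_x,z_x)\longmapsto(sb_x,s^2z_x),\qquad s>0,
\end{equation}
which multiply row $x$ and column $x$ of $G^{-1}$ by $s$.

An \emph{extended system} has one more site $o$, with a deterministic $z_o\in\C_+$. It is joined to $\La$ by a deterministic real vector supported on non-absorbing sites. All of the above applies to it.

For a real function $\phi$ on the sites, define
\[
\cE(\phi)=\frac12\sum_{a,b}P_{ab}(\phi_a-\phi_b)^2,\qquad e_x(\phi)=4\sum_a\Ga_a(\phi_a-\phi_x)^2|G_{xa}|^2,
\]
so that $\sum_x\Ga_xe_x=2\cE$. For complex or vector-valued $\phi$, we sum over the real components. We have
\begin{equation}\label{der}
|\nabla_{z_x}\cE(\phi)|\le e_x(\phi),\qquad
\partial_{z_x}\partial_{\bar z_x}\cE(\phi)=-4\Big(\sum_a\Ga_a(\phi_a-\phi_x)|G_{xa}|^2\Big)^2 .
\end{equation}
Indeed, we may assume that $\phi_x=0$. Then $\cE=\sum\phi_a^2-\sum\phi_a\phi_b|S_{ab}|^2$ only involves $a,b\neq x$. For these indices, $S_{ab}$ is holomorphic in $z_x$, with derivative $2i\sqrt{\Ga_a\Ga_b}\,G_{xa}G_{xb}$. Both claims follow, the first one because $\|S\|=1$.

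An \emph{energy} $\cH$ is a bounded sum or integral, with nonnegative deterministic coefficients, of quantities $\cE(\phi)$ for the system or for extended systems. Its \emph{density} $e_x$ is the same combination of the $e_x(\phi)$. A bounded continuous function $F$ of the matrix is \emph{controlled by $\cH$} if, at every absorbing $x\in\La$, it is invariant under \eqref{scal} and locally Lipschitz in $z_x$ with $|\nabla_{z_x}F|\le e_x$. It is \emph{superharmonic} if it is so in each of these $z_x\in\C_+$. By \eqref{der}, an energy is superharmonic and controlled by itself.

We shall let the law of $V_x$ depend slightly on $\Ga_x$. Given probability densities $\mu_t(\cdot\,|\,b)$, the \emph{law associated with $\Ga$} is the following: the off-diagonal entries keep their law, and given these the $V_x$ are independent with densities $\mu_{\Ga_x}(\cdot\,|\,b_x)$. The proof of the next theorem is postponed to Section \ref{s:comp}.

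\begin{Th}\label{comp}
There are $\eta_0\ge1/A$ and $\gamma\in(0,10^{-3})$, with $\gamma\ge c$ under {\rm(P)} and $\gamma\ge cW^{-2}$ under {\rm(G)}, and densities $\mu_t(\cdot\,|\,b)\le2\mu$ for $0\le t\le\eta_0$, with $\mu_0=\mu$, such that the following holds.

Let $B\subset\La$ and $0\le\eta'<\eta\le\eta_0$. Fix values $\Ga_y\in\{0\}\cup[\eta,\eta_0]$ outside $B$. Let $\E_t$ refer to the system with $\Ga=t$ on $B$ and its associated law. Let $\E_{\eta,\eta'}$ refer to the system obtained from that of $\E_\eta$ by lowering the absorption on $B$ to $\eta'$ and adding to the $V_x$, $x\in B$, independent Cauchy variables of scale $\eta-\eta'$. Let $F$ be controlled by $\cH$.
\begin{itemize}
\item[(i)] If $\eta'\ge\eta^{1+\gamma}$, then $|\E_{\eta'}F-\E_{\eta,\eta'}F|\le\eta^{2\gamma}\,\E_\eta\cH$.
\item[(ii)] If $F$ is superharmonic, then $\E_{\eta'}F\le\E_\eta F+\eta^\gamma\,\E_\eta\cH$.
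\end{itemize}
\end{Th}

We may assume that $\eta_0\le W^{-C}$ for a large $C$. For $0<\eta\le\eta_0$, let $\rho=\eta^{-4}$. Let $m^\rho_x$ be the quantity $\sum_aP_{xa}|x-a|^2$ for the system $\D(x,\rho)$ with $\Ga\equiv\eta$ and its associated law. The \emph{conductivity} is
\[
\sigma(\eta)=W^{-2}\sum_{x\in\{1,\ldots,W\}^2}\E\, m_x^\rho .
\]
The following theorem is the heart of the paper. It is proved in Section \ref{s:cond}.

\begin{Th}\label{cond}
There is a quantity $A$ such that $\sigma(2^{-50J})\le\eps$ for all $\eps\in(0,1)$ and all integers $J\ge(A/\eps)^{200}$.
\end{Th}

\subsection{Crossing an annulus}

\begin{propo}\label{ann}
Let $\theta\ge1$ be a constant and let $\delta=1/\lceil100\theta/\gamma\rceil$. There is $L\le e^A$, larger than any prescribed $A$, with the following property. Let $\La=\{r_0<|x-x_0|\le r_0L^\delta\}$, where $L\le r_0\le L^{2-\delta}$. Let $I$ and $O$ be its inner and outer layers of width $W$. Then, for the original law and $\Ga=0$,
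\[
\p\big(\|G_{IO}\|>L^{30-\theta/2}\big)\le L^{-\gamma/100}.
\]
\end{propo}

\begin{proof}
We take $x_0=0$ to lighten notation. Let $s=\gamma/(80\theta)$ and $\eps=\exp(-C/(s\delta))$ with $C$ large, so that $\eps\ge1/A$. By Theorem \ref{cond}, there is $\eta\ge e^{-A}$, smaller than any prescribed $1/A$, with $\sigma(\eta)\le\eps$. Set $L=\eta^{-20}$.

Fix a vector $u$ supported on $I$, with entries $\pm L^{-5}$. For $r\ge2r_0$, let $\E^{r}$ refer to $\Ga=\eta\mathbf 1_{|x|>r}$. Set
\[
\Sigma=u^TGu,\qquad Y=\im\Sigma=\sum_x\Ga_x|(Gu)_x|^2,\qquad M(r)=\E^r\min(Y,1)^s .
\]
As $|I|\le L^3$, Lemma \ref{weg} gives $\E^rY\le L^{-1}$. We claim that, when $6r\le r_0L^\delta$,
\begin{equation}\label{rec}
M(5r)\le C\eps^sM(r)+\eta^{\gamma/2}.
\end{equation}

For $w=a+iy\in\C_+$, extend the system by a site $o$ joined through $u$, with $z_o=-\bar w$. Quantities relative to this system carry an index $w$. Then $G^w_{oo}=-1/(\Sigma-\bar w)$ and
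\[
T_w:=\cE_w(\mathbf 1_o)=1-|S^w_{oo}|^2=\frac{4yY}{(a-\re\Sigma)^2+(y+Y)^2}.
\]
Let $\phi$ be $1/r$-Lipschitz with values in $[0,1]$, equal to $1$ at $o$ and for $|x|\le2r$, and to $0$ for $|x|\ge4r$. With $d\lambda=\mathbf 1_{y\le1}\,y^{s-2}\,da\,dy$, define
\[
F=\int\frac{T_w\,(\cE_w(\phi)+\eps)}{T_w+\cE_w(\phi)+\eps}\,d\lambda(w).
\]
The integrand is a concave increasing function of two superharmonic functions, so $F$ is superharmonic. Moreover,
\begin{equation}\label{intT}
\frac{2\pi}s\min(Y,1)^s\le\int T_w\,d\lambda=4\pi\int_0^1\frac{Y}{Y+y}\,y^{s-1}dy\le\frac{4\pi}s,
\qquad \int T_w^2\,d\lambda\le4\pi .
\end{equation}

The derivative of the integrand is at most $1$ in $T_w$, and at most $\min(1,T_w/\eps)^2$ in $\cE_w(\phi)$. The identity $G^w_{xx'}=G_{xx'}-G^w_{xo}(Gu)_{x'}$ gives
\[
e^w_x(\phi)\le2e_x(\phi)+C(Y+y)|G^w_{xo}|^2 .
\]
Also $T_wY\le4y$, and $4y|G^w_{xo}|^2$ is the density of $T_w$. Hence $F$ is controlled by
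\[
\cH=C\eps^{-2}\Big(\cE(\phi)+\int T_w\,d\lambda\Big).
\]

Under $\E^r$, Lemma \ref{conc}(ii) gives $\E^r\cH\le C\eps^{-2}/s$. It also shows that $\sup_w\cE_w(\phi)\le C\eps$ outside an event of probability $C\eta/\eps$. In that case,
\[
F\le\int\min(T_w,C\eps)\,d\lambda\le C\int_0^\infty\min\big(1,\sqrt{\eps Y/y}\big)\,y^{s-1}dy\le\frac Cs(\eps Y)^s .
\]
Under $\E^{5r}$, we have $\cE_w(\phi)=T_w$, so $F\ge\frac12\int T_w\,d\lambda$. Theorem \ref{comp}(ii), with $B=\{r<|x|\le5r\}$ and $\eta'=0$, together with \eqref{intT}, now gives \eqref{rec}.

By the choice of $\eps$, we have $C\eps^s\le5^{-2/\delta}$, and \eqref{rec} can be iterated at least $\frac\delta2\log_5L$ times. We reach a radius $r$ such that $O\subset\{|x|>r\}$ and $M(r)\le3L^{-\gamma/40}$. Thus $Y\le L^{-\theta}$ outside an event of probability $3L^{-\gamma/80}$.

Denote by $G'$ and $z'$ the variables of this last system, and choose the signs of $u$ at random. For any given $G'$, $x$ and $x'\in I$, we have $|(G'u)_x|\ge L^{-5}|G'_{xx'}|$ with probability at least $1/2$. Applying this to the largest entry, we get
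\[
\max\{|G'_{xx'}|:x'\in I,\ |x|>r\}\le L^{6-\theta/2}
\]
outside an event of probability $6L^{-\gamma/80}$.

Finally, couple this system with the original one so that only the $z_x$, $|x|>r$, differ. Then $G=G'+G'\diag(z-z')\,G$. By Lemma \ref{weg} and the decay of $\mu$, both $\|G\|$ and $\max|z_x-z'_x|$ are at most $L^6$ with probability at least $1-L^{-1}$. The proposition follows.
\end{proof}

\subsection{Fractional moments}\label{ss:fm}

This step is a variant of the finite-volume criteria of \cite{ASFH} for the method of Aizenman and Molchanov \cite{AM}. Let $G=(\bX-E)^{-1}$ on the torus, and let $U$ be a disc centred at $x$, with $y\notin U$. Suppose that
\[
|G_{xy}|\le\Xi\,\|G_{Uy}\|,
\]
where $\Xi$ depends only on the block $\bX_U$.

Let $\hat G$ be the Green function obtained when this block is replaced by $-i$, and let $\Delta=\bX_U+i$. Since $\|\hat G_{UU}\|\le1$, the resolvent identity gives
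\[
\|G_{Uy}\|\le(1+\|G_{UU}\|\|\Delta\|)\|\hat G_{Uy}\|,\qquad \|\hat G_{Uy}\|\le(1+\|\Delta\|)\|G_{Uy}\| .
\]
The matrix $\hat G$ is independent of $\bX_U$. Given the other entries, $\|G_{UU}\|$ and $\|\Delta\|$ have moments of order $1/2$ bounded by $C|U|^2$, by Lemma \ref{weg}. Use H\"older's inequality in the first bound, and use the second one on the event that $\|\Delta\|$ is below its median. This gives
\begin{equation}\label{crit}
\E|G_{xy}|^{1/20}\le C|U|^{2}\,\big(\E\,\Xi^{1/10}\big)^{1/2}\max_{x'\in U}\E|G_{x'y}|^{1/20}.
\end{equation}

First take $U=\D(x,W)$ and $\Xi=|b_x|/|X_{xx}-E|$. The factor in \eqref{crit} is then at most $W^C|E|^{-1/20}$. We choose $C_0$ so that it is at most $|E|^{-1/40}\le1/2$ for $|E|>W^{C_0}$.

For $|E|\le W^{C_0}$, take $L$ as in Proposition \ref{ann}, suppose that $n\ge L^3$, and let $U=\D(x,2L^2)$. Cut $\{L<|\cdot-x|\le L^2\}$ into $1/\delta$ annuli $\La_k$ as in the proposition. Let $D_k$ be the disc with the same outer radius as $\La_k$. Two geometric resolvent identities, across the outer and the inner boundary of $\La_k$, show that we may take
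\[
\Xi=\Xi_0\,\|\bX_U\|^2\max_k\|G^{D_k}\|,\qquad \Xi_0=\min_k\|G^{\La_k}_{IO}\| .
\]
The annuli are independent, so $\p(\Xi_0>L^{30-\theta/2})\le L^{-\theta}$. By Lemma \ref{weg} and H\"older's inequality, $\E\,\Xi_0^{1/4}\le L^{C_1-\theta/8}$, and the factor in \eqref{crit} is at most $L^{C_1-\theta/40}$, for an absolute constant $C_1$. We fix $\theta=40(C_1+1)$.

Iterate \eqref{crit}, starting from $\E|G_{xy}|^{1/20}\le C$. For $|x-y|\ge L^3$ and all $E\in\R$, we get
\begin{equation}\label{fm}
\E|G_{xy}(E)|^{1/20}\le C(1+|E|)^{-5}\,2^{-|x-y|/(4L^2)} .
\end{equation}

\subsection{End of the proof}\label{ss:end}

We pass to eigenvectors in the usual way, see \cite[Chapter 7]{AW}. Let $s=1/40$ and $|x-y|\ge L^3$. The rational function $\varphi(E)=G_{xy}/G_{xx}$ does not depend on $X_{xx}$. It equals $\bv_i(y)/\bv_i(x)$ at the $i$-th eigenvalue, whenever $\bv_i(x)\ne0$. The integral over $X_{xx}\in\R$ of the spectral measure at $x$ is Lebesgue measure. Hence
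\[
\E\sum_i|\bv_i(x)|^{2-s}|\bv_i(y)|^s\le C\int\E|\varphi(E)|^s\,dE .
\]
Schur's formula and Lemma \ref{weg} give $\E|G_{xx}|^{-2s}\le W^C(1+|E|)$. By the Cauchy--Schwarz inequality and \eqref{fm}, the integral term is at most $e^{-|x-y|/L^3}$. Exchanging $x$ and $y$ and applying the Cauchy--Schwarz inequality again, we get \eqref{corr} with $\xi=L^3\le e^A$. For $|x-y|<L^3$, the sum in \eqref{corr} is at most $1$. Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(i) By Markov's inequality, with probability at least $1-3/N$ we have $|\bv_i(x)\bv_i(y)|\le N^3e^{-|x-y|/\xi}$ for all $i,x,y$. It suffices to choose $x$ with $|\bv_i(x)|\ge N^{-1/2}$.

(ii) Almost surely, for large $k$, the off-diagonal entries in $\D(0,2k)$ are bounded by $k$. If $\psi\in\ell^2$ and $\bX\psi=\pm i\psi$, summation by parts then gives
\[
\sum_{|x|\le k}|\psi_x|^2\le CW^2k\sum_{||x|-k|\le W}|\psi_x|^2 .
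\]
Dividing by $k$ and summing over $k$ shows that $\psi=0$. So $\bX$ is essentially self-adjoint, and it is the strong resolvent limit of torus matrices which agree with it on growing discs. The bound follows from \eqref{corr} and Fatou's lemma. It implies pure point spectrum by the RAGE theorem \cite[Chapter 2]{AW}.
\end{proof}

\section{Proof of Theorem \ref{cond}}\label{s:cond}

\subsection{Reduction to Cauchy variables}

Let $\La$ be a square, let $\E_\eta$ refer to $\Ga\equiv\eta$, and let $\ell(x)=x\in\R^2$. Lemma \ref{conc}(i) at $\eta_0$ and Theorem \ref{comp}(ii) give $\E_\eta\cE(\ell)\le A|\La|$ for all $\eta\le\eta_0$. By Lemma \ref{conc}(i) again, $\sigma(\eta)\le A$. So we can choose a power of two $\Om\le A/\eps$, larger than a large constant, such that
\[
\Om\ge\max\big(100/(\gamma\eps),\,1/\eta_0\big),\qquad 2\,\E_\eta\cE(\ell)\le\Om|\La|,\qquad\sigma(\eta)\le\Om\qquad(\eta\le\eta_0).
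\]
Suppose that $J\ge\Om^{200}$ and $\sigma(2^{-50J})>\eps$. We take $\La$ very large in terms of $J$ and look for a contradiction.

Call \emph{scales} the $J$ numbers $r=2^k$, $20J\le k<21J$. For a scale $r$, set
\[
\phi_r(x)=(re^{ix_1/r},re^{ix_2/r}),\qquad \cD_r=\cE(\ell)-\cE(\phi_r).
\]
This measures the energy of the pairs at distance larger than $r$, and it is controlled by $2\cE(\ell)$.

For $\eta=2^{-J}$, Lemma \ref{conc}(i) gives $\E_\eta\cD_r\le C\rho^4r^{-2}|\La|\le2^{-J}|\La|$. For $\eta=2^{-50J}$, the bound $1-P_{xx}\le4\eta\im G_{xx}$ and Lemma \ref{weg} give $\E_\eta\cE(\phi_r)\le Cr^2\eta|\La|\le2^{-J}|\La|$. So $\E_\eta\cD_r$ increases by at least $\eps|\La|/3$ as $\eta$ decreases from $2^{-J}$ to $2^{-50J}$.

Cut this range into at most $5/\gamma$ intervals $[\eta',\eta]$ with $\eta'\ge\eta^{1+\gamma}$. By the pigeonhole principle and Theorem \ref{comp}(i), one of these intervals satisfies
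\begin{equation}\label{window}
\E_{\eta,\eta'}\cD_r-\E_\eta\cD_r\ge4|\La|/\Om\qquad\text{for at least $J/\Om$ scales $r$.}
\end{equation}
We fix this interval. From now on the added variables are exactly Cauchy, and we are free to reveal them in any order.

\subsection{A Brownian flow}

Split the absorption at each site into two \emph{ports}, by writing $z_x=V_x+i\eta'+\zeta_x$. The \emph{permanent} port has strength $y=\eta'$. The \emph{movable} port has strength $y=\im\zeta_x$, and initially $\zeta_x=i(\eta-\eta')$. Functions of the sites are viewed as functions of the ports. The matrix $\delta_{ab}+2i\sqrt{y_ay_b}\,G_{ab}$, indexed by the ports, is symmetric and unitary, and it defines the same energies $\cE(\phi)$ as before.

To \emph{run} a movable port means to let $d\zeta_a=2iy_a\,d\beta_a$. Here the $\beta_a$ are independent complex Brownian motions with $d\beta_a\,d\bar\beta_a=dt$, each with its own clock. Thus $\zeta_a$ is a time-changed planar Brownian motion. If the port is run forever, $\zeta_a$ converges to its exit point from $\C_+$. The port is then \emph{closed}, and we discard it. The exit points are independent Cauchy variables of scale $\eta-\eta'$. So any adapted procedure which ends by closing all movable ports leads from $\E_\eta$ to $\E_{\eta,\eta'}$. Along it, bounded superharmonic functions are supermartingales.

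Write $y_a=|h_a|^2$, where $dh_a=h_a(d\beta_a-dt/2)$ for a running port. Changing phases, we set
\[
\Phi=\diag(h_a/\bar h_a),\qquad S=\Phi+(2ih_ah_bG_{ab})_{a,b},\qquad P_{ab}=|S_{ab}|^2 .
\]
Let $\Pi$ be the set of running ports, and also the projection on it. Let $dw=\Pi\bar\Phi\diag(d\beta_a)$. For $T=S-\Phi$, It\^o's formula gives
\[
dT=T\,dw\,T+\Phi\,dw\,T+T\,dw\,\Phi-\tfrac12(\Pi T+T\Pi)\,dt,\qquad d\Phi=\Phi\,dw\,\Phi-d\bar w-\Pi\Phi\,dt .
\]
For each of the two coordinates of $\ell$, let $K=S^*\ell S-\ell=S^*[\ell,S]$. Adding the two equations, and then applying It\^o's formula again, we get
\begin{align}
dS&=S\,dw\,S-d\bar w-\tfrac12(\Pi S+S\Pi)\,dt,\label{dS}\\
dK&=S^*d\bar w\,K+K\,dw\,S+\big(S^*\Pi\diag(K)S-\tfrac12(\Pi K+K\Pi)\big)\,dt.\label{dK}
\end{align}
Expressions which are quadratic in $\ell$ are summed over the two coordinates. Set
\[
m_x=\sum_aP_{xa}|x-a|^2=(K^2)_{xx},\qquad q_x=\sum_{a\text{ permanent}}P_{xa},
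\]
\[
I_0=\sum_{x\in\Pi}K_{xx}^2,\qquad I_1=\sum_{x,y\in\Pi}|S_{xy}K_{xy}|^2,\qquad I_2=\sum_{x,y,z\in\Pi}|S_{xy}S_{xz}K_{zy}|^2 .
\]
Note that $K_{xx}=\sum_aP_{xa}(\ell_a-\ell_x)$, and that $\|K\|_2^2=\sum_xm_x=2\cE(\ell)$ has expectation at most $\Om|\La|$ at any stopping time.

By \eqref{dS}, for $a\ne b$, the drift of $P_{ab}$ is $((1-P)\Pi(1-P))_{ab}$. In particular $P_{ab}$ is a submartingale when $a$ and $b$ are permanent, and
\begin{equation}\label{dE}
\text{the drift of $\cE(\phi)$ is }\ -\sum_{x\in\Pi}\Big|\sum_aP_{xa}(\phi_a-\phi_x)\Big|^2 .
\end{equation}

\begin{lem}\label{flow}
\begin{itemize}
\item[(i)] For any procedure, $\E\int\big(I_0+\sum_{x\in\Pi}q_xm_x\big)\,dt\le C\Om|\La|$.
\item[(ii)] A running port $x$ contributes at most $C\min(r^2,m_x^{3/2}/r)$ to the drift of $\cD_r$. The sum of these bounds over all scales is at most $Cm_x$.
\item[(iii)] If a fixed set $\Pi$ is run during $[0,t_0]$, with $t_0\le1$, then
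\[
\int_{t_0/3}^{2t_0/3}\E I_2\,dt\le\frac C{t_0^2}\int_0^{t_0}\E I_0\,dt,\qquad \E\|K(t)-K(0)\|_2^2\le Ct_0\Om|\La|\quad(t\le t_0).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) The bound on $I_0$ is \eqref{dE} for $\phi=\ell$. Let $d_x=\sum_aP_{xa}(a-x)$. The drift of the sum of the $m_a$ over the permanent ports is
\[
\sum_{x\in\Pi}\ \sum_{a\text{ permanent}}P_{ax}\big(m_x+2(x-a)\cdot d_x\big)\ \ge\ \sum_{x\in\Pi}\big(q_xm_x-2\sqrt{q_xm_x}\,|d_x|\big).
\]
This is at least $\frac12\sum_{x\in\Pi} q_xm_x-2I_0$, which gives the other bound.

(ii) For each coordinate,
\[
\Big|\sum_aP_{xa}\,r\big(e^{i(\ell_a-\ell_x)/r}-1\big)\Big|\le\min\Big(2r,\ |K_{xx}|+\frac{m_x}{2r}\Big),
\]
and $|K_{xx}|\le\sqrt{m_x}$. The first claim follows from \eqref{dE}. For the second one, sum separately over $r\le\sqrt{m_x}$ and $r>\sqrt{m_x}$.

(iii) The second bound follows from \eqref{dK} and the unitarity of $S$. For the first one, let $U_{xy}=S_{xy}K_{xy}$, all indices being in $\Pi$. By \eqref{dK},
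\[
dK_{xx}=2\re\sum_yU_{xy}\,dw_y+\Big(\sum_yP_{xy}K_{yy}-K_{xx}\Big)dt .
\]
As $\|P\|\le1$, we get $\frac d{dt}\E I_0\ge2\E I_1-4\E I_0$. Next, by \eqref{dS} and \eqref{dK}, the coefficient of $d\bar w_z$ in $dU_{xy}$ is $S_{xy}\bar S_{zx}K_{zy}-\mathbf 1_{x=y=z}K_{xx}$. The drift of $U_{xy}$ is
\[
-(2+\delta_{xy})U_{xy}+\sum_zP_{xz}U_{zy}+S_{xy}\big(S^*\Pi\diag(K)S\big)_{xy},
\]
a matrix of Hilbert--Schmidt norm at most $4\sqrt{I_1}+\sqrt{I_0}$. Hence $\frac d{dt}\E I_1\ge\frac12\E I_2-C\,\E(I_0+I_1)$. It remains to integrate these two differential inequalities against nested cutoff functions with derivatives $O(1/t_0)$.
\end{proof}

\subsection{The order in which the ports are closed}

For $j=0,1,\ldots,21J$ in turn, we perform two phases.
\begin{itemize}
\item \emph{Thinning.} As long as some movable port has $m_x<4^j$, run this port alone until $m_x=2\cdot4^j$, or until it is closed.
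\item \emph{Mixing.} Run all the remaining movable ports for a time $t_0=\Om^{-23}$.
\end{itemize}
At the end, we close the ports which are left. After the $j$-th thinning, all movable ports have $m_x\ge4^j$. So their expected number is at most $4^{-j}\Om|\La|$.

\begin{lem}\label{thin}
The $j$-th thinning has almost surely finitely many runs, and it increases $\E\cD_r$ by at most $C2^j\Om|\La|/r$.
\end{lem}

\begin{proof}
When $x$ runs alone, \eqref{dS} shows that all the $P_{xa}$, $a\neq x$, stay proportional to $\tau=1-P_{xx}$, and that
\[
d\tau=2\tau\re(S_{xx}\,dw_x)-\tau^2dt .
\]
So $m_x$ is a nonnegative supermartingale, and each run closes the port with conditional probability at least $1/2$. The expected number of runs is therefore at most $C4^{-j}\Om|\La|$.

During a run, $\tau\le\tau_*$, where $\tau_*$ is the largest value in $[0,1]$ compatible with $m_x\le2\cdot4^j$. The drift of $\tau^2-4\tau_*\tau$ is $2\tau^2+4\tau^2(\tau_*-\tau)\ge2\tau^2$. Hence $\E\int\tau^2dt\le2\tau_*^2$, given the start of the run. By \eqref{dE}, the drift of $\cD_r$ is proportional to $\tau^2$. By Lemma \ref{flow}(ii), applied to the row corresponding to $\tau=\tau_*$, it is at most $C(\tau/\tau_*)^2\,8^j/r$. So each run contributes at most $C8^j/r$.
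\end{proof}

To a scale $r$ we attach the level $j$ such that $2^j=\Om^{-3}r$. By Lemma \ref{thin}, the thinnings up to level $j$ increase $\E\cD_r$ by at most $|\La|/\Om$. We now discard two families of scales.

By Lemma \ref{flow}(ii), the expected integral of the positive part of the drift of $\cD_r$, summed over all mixing phases and all scales, is at most $CJt_0\Om|\La|$. So the share of a given scale exceeds $|\La|/\Om$ for at most $J/(4\Om)$ scales.

By Lemma \ref{flow}(i), the expected integral of $I_0+\sum q_xm_x$ over the $j$-th mixing phase exceeds $C\Om^2|\La|/J$ for at most $J/(4\Om)$ levels.

Fix a scale $r$ which satisfies \eqref{window} and is in neither family. By Lemma \ref{flow}(iii), there is a deterministic time in its mixing phase at which
\begin{equation}\label{small}
\E I_2+\E\sum_{x\in\Pi}q_xm_x\le Ct_0^{-3}\Om^2|\La|/J\le C\Om^{-129}|\La| .
\end{equation}
\emph{Everything is now evaluated at that time.} Thus $\Pi$ is the set of all remaining movable ports, and
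\begin{equation}\label{number}
\E|\Pi|\le\Om^7|\La|/r^2 .
\end{equation}

So far, $\E\cD_r$ has increased by at most $2|\La|/\Om$. By \eqref{window}, it will still increase by at least $2|\La|/\Om$. Since $\E\cE(\ell)$ can only decrease, $\E\cE(\phi_r)$ will lose at least this amount. The pairs of permanent ports lose nothing on average. Therefore
\begin{equation}\label{present}
\E\sum_{x\in\Pi}\sum_aP_{xa}\min(|x-a|^2,8r^2)\ge2|\La|/\Om .
\end{equation}

\subsection{A lower bound on $I_2$}

Partition the plane into \emph{small} squares of side $r_1=\Om^6r$, grouped into \emph{large} squares of side $r_2=\Om^{20}r$. Translate the partition by an independent uniform vector. For $k=1,2$, let $\mathcal L_k$ be the sum of the $P_{xa}$ such that $x\in\Pi$ and such that $a$ is permanent or lies in another square of side $r_k$.

\smallskip
\emph{First step: little leaks out of the squares.} At the start of the mixing phase, the row $x\in\Pi$ of $K$ had norm $\sqrt{m_x}\ge2^j$. If now $m_x<4^{j-1}$, this row has moved by at least $2^{j-1}$. So \eqref{small} and Lemma \ref{flow}(iii) give
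\[
\E\sum_{x\in\Pi}q_x\le4^{1-j}\Big(\E\sum_{x\in\Pi}q_xm_x+Ct_0\Om|\La|\Big)\le C\Om^{-16}|\La|/r^2 .
\]
The grid of side $r_k$ separates $x$ from $a$ with probability at most $2|x-a|/r_k$. Moreover $\E\sum_{x\in\Pi}\sqrt{m_x}\le\Om^4|\La|/r$, by \eqref{number} and the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{leak}
\E\mathcal L_1\le C\Om^{-2}|\La|/r^2,\qquad \E\mathcal L_2\le C\Om^{-16}|\La|/r^2 .
\end{equation}
Let $M$ be obtained from $[\ell,S]$ by keeping only the entries between ports of $\Pi$ in the same small square. By \eqref{present} and \eqref{leak}, $\E\|M\|_2^2\ge|\La|/\Om$.

\smallskip
\emph{Second step: crowded squares carry little energy.} Call a large square \emph{crowded} if it contains more than $\Om^{53}$ ports of $\Pi$. It is because the dimension is two that this threshold can be taken independent of $r$.

Let $\Theta(t)=\sqrt{\Om^8+t^2}-\Om^4$. For $|\phi|\le1$, consider
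\[
F=\Theta(\cE(\phi))+8\Om^{-4}\big(\cE(\phi)+\cE(\phi^2)\big).
\]
We have $0\le\Theta'\le1$ and $\Theta''\le\Om^{-4}$ on $[0,\infty)$, and
\[
(\phi_a-\phi_x)^2=(\phi_a^2-\phi_x^2)-2\phi_x(\phi_a-\phi_x).
\]
So \eqref{der} shows that $F$ is superharmonic and controlled by $C\cE(\phi)$.

Let $Q$ be a large square at distance at least $30r_2$ from the boundary of $\La$. The other squares contribute $o(|\La|)$ to $\|M\|_2^2$. For each coordinate, choose $\phi$ as in Lemma \ref{conc}(ii), with radius $2r_2$ and a suitable centre, equal on $Q$ to $\ell/(4r_2)$ plus a constant. That lemma gives $\E F\le C\Om^{-2}$ at absorption $2^{-J}$. By Theorem \ref{comp}(ii) and the supermartingale property, this bound still holds at the present time. Thus
\[
\E(\cE(\phi)-\Om^4)_+\le C\Om^{-2}.
\]
The contribution of $Q$ to $\|M\|_2^2$ is at most $Cr_2^2\cE(\phi)$. So the expected contribution of the crowded squares is at most
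\[
C\Om^{-2}|\La|+Cr_2^2\,\Om^4\,\Om^{-53}\,\E|\Pi|\le C\Om^{-2}|\La| .
\]
Remove the crowded squares from $M$. We still have $\E\|M\|_2^2\ge|\La|/(2\Om)$.

\smallskip
\emph{Third step: conclusion.} As $[\ell,S]=SK$, we have
\[
\|M\|_2^2=\Tr M^*SK=\sum_{x,y,z}\overline{M_{xy}}\,S_{xz}K_{zy} .
\]
Each block of $M$ is the commutator of a contraction with a function of oscillation at most $r_1$. So $\|M\|\le r_1$. The terms where $z$ is permanent, or is not in the large square of $x$, have a sum bounded by $C\|M\|\sqrt{\mathcal L_2}\,\|K\|_2$. By \eqref{leak}, its expectation is at most $C\Om^{-3/2}|\La|$.

There are at most $\Om^{106}|\Pi|$ other nonzero terms, and $|M_{xy}|\le r_1|S_{xy}|$. The Cauchy--Schwarz inequality gives
\[
\frac{|\La|}{3\Om}\le Cr_1\,(\E I_2)^{1/2}\,\big(\Om^{106}\,\E|\Pi|\big)^{1/2}.
\]
By \eqref{number}, $\E I_2\ge c\,\Om^{-127}|\La|$. This contradicts \eqref{small}, and Theorem \ref{cond} is proved. \qed

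\section{Proof of Theorem \ref{comp}}\label{s:comp}

\subsection{The modified densities}

Let $\cC_t$ be the convolution with the Cauchy law of scale $t$, and let $g_t=\mu-\cC_t\mu$. Writing $g_t$ as an average of second differences of $\mu$, we see that
\[
\int g_t=0,\qquad |g_t(v)|+|g_t'(v)|\le At/(1+v^2).
\]
We would like to take $\mu_t=\mu+g_t$, but this function can have negative tails. So we truncate $g_t$. Under (G), we also move it by the scaling \eqref{scal} to a region where $\mu$ is not small.

Let $m=\kappa$ under (P). Under (G), let $m=9W^2$, which bounds the number of neighbours of a site. Set
\[
\gamma=\frac1{400(m+10)},\qquad R=t^{-4\gamma},\qquad \bar g_t=g_t\mathbf 1_{[-R,R]}+\Big(\int_{|v|>R}g_t\Big)\mathbf 1_{[0,1]},
\]
\[
k_t(v,b)=\bar g_t(v)\ \text{ under (P)},\qquad
k_t(v,b)=R\,\bar g_t(Rv)\prod_{j}\frac{\sqrt R\,f(\sqrt R\,b^{(j)})}{f(b^{(j)})}\ \text{ under (G)},
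\]
where the $b^{(j)}$ are the coordinates of $b$. We define $\mu_t=\mu+k_t$, with $k_0=0$.

Take $\eta_0=(A/\gamma)^{-C/\gamma^2}$ with $A$ and $C$ large enough. This is again of the form $1/A$. Since $R^{m+10}=t^{-1/100}$, Hypothesis \ref{h2} gives
\begin{equation}\label{k}
\int k_t\,dv=0,\qquad |k_t|\le t^{9/10}\mu\le\mu/2\qquad(t\le\eta_0).
\end{equation}

Call a law \emph{admissible} if the off-diagonal entries have their original law and if, given these, the $V_x$ are independent with densities $\nu_x(\cdot\,|\,b_x)$ which are fixed convex combinations of the $\cC_{t'}\mu_t$, $t,t'\le\eta_0$. Then
\begin{equation}\label{nu}
\nu_x\le\min\Big(C,\frac A{1+v^2}\Big),\qquad \nu_x\ge\frac1A\ \text{ on }[-1,1],\qquad \nu_x(\cdot\,|\,b)\le3\nu_x(\cdot\,|\,b').
\end{equation}
Under (P), $\nu_x$ does not depend on $b_x$.

\subsection{Two preliminary lemmas}

Fix an absorbing site $x\in\La$, with $\Ga_x\le\eta_0$. We write $G(z)$, $F(z)$ and $e_x(z)$ for the values obtained when $z_x$ is replaced by $z$.

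\begin{lem}\label{loc}
For an admissible law, $a\ne x$, and $z\in\C_+$ with $|z|\ge1$,
\[
\E|G_{xa}(z)|^2\le\frac A{\im z}\,\E|G_{xa}|^2 .
\]
This also holds for extended systems.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the set of neighbours of $x$ in $\La$, and let $b=(X_{xy})_{y\in\mathcal N}$. Condition on all variables except $b_x$, $V_x$ and the $V_y$, $y\sim x$.

Let $G^{(x)}$ be the Green function with $x$ deleted. Set $Q=G^{(x)}_{\mathcal N\mathcal N}$ and $\psi=G^{(x)}_{\mathcal Na}$. Let $\hat Q$ and $\hat\psi$ be the same objects when each $V_y$, $y\in\mathcal N$, is replaced by $i$. They are now deterministic, and $\|\hat Q\|\le1$. With $D=\diag(i-V_y)$, the resolvent identity and Schur's formula give
\[
\hat\psi=(1+\hat QD)\psi,\qquad
G_{xa}=\frac{b^T\psi}{z_x+b^TQb}=-G_{xx}\,b^T\hat\psi-G_{x\mathcal N}D\hat\psi .
\]

For the upper bound, take $z_x=z$. Then $|G_{xx}|\le(1+|b|\|G_{x\mathcal N}\|)/|z|$ and $|G_{xy}|^2\le\im G_{yy}/\im z$, while $\int\im G_{yy}\,dV_y\le\pi$. By the last expression for $G_{xa}$ and \eqref{nu},
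\[
\E|G_{xa}(z)|^2\le A|\hat\psi|^2/\im z .
\]

For the lower bound, the conditional law dominates $1/A$ times a law under which $b$ is independent of the $V$'s. Under (P) this is the law itself, and under (G) we take the $V$'s uniform on $[-1,1]$. By Lemma \ref{weg}, with probability at least $1/A$ we have $|V_x|\le1$, $\|D\|\le A$ and $\|Q\|\le A$. Then $|\psi|\ge|\hat\psi|/A$ and
\[
|G_{xa}|\ge\frac{|b^T\psi|}{A(1+|b|^2)} .
\]
The average of $|b^T\psi|^2$ over $b$ is $|\psi|^2$, and that of $|b^T\psi|^2(1+|b|^2)^2$ is at most $A|\psi|^2$. By the Cauchy--Schwarz inequality, $\E|G_{xa}|^2\ge|\hat\psi|^2/A$.
\end{proof}

Set $\|h\|_*=\int|h(v)|\log(2+|v|)\,dv$, and use the same notation for measures.

\begin{lem}\label{osc}
For an admissible law and a controlled function $F$, we have, for all $v\in\R$,
\begin{equation}\label{osc1}
\E|F(v+i\Ga_x)-F(1+i\Ga_x)|\le A\log\frac{2+|v|}{\Ga_x}\ \E e_x .
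\end{equation}
Consequently, if $\int h(v,b)\,dv=0$ and $|h(v,b)|\le h_0(v)$, then
\[
\Big|\E\int h(v,b_x)F(v+i\Ga_x)\,dv\Big|\le A\log(1/\Ga_x)\,\|h_0\|_*\,\E e_x .
\]
\end{lem}

\begin{proof}
For $|v|\le1$, integrate the gradient horizontally and use the lower bound in \eqref{nu}. For $|v|>1$, go up from $v+i\Ga_x$ to the height $|v|$, across to $1+i|v|$, and down to $1+i\Ga_x$. On this path $|z|\ge1$, so Lemma \ref{loc} gives $\E e_x(z)\le A\,\E e_x/\im z$.
\end{proof}

\subsection{Proof of Theorem \ref{comp}}

(i) Both expectations concern the absorption $\eta'$ on $B$. Interpolate linearly between the densities $\mu_{\eta'}$ and $\cC_{\eta-\eta'}\mu_\eta$, at all sites of $B$ simultaneously. The intermediate laws are admissible. The derivative of $\E F$ is
\[
\sum_{x\in B}\E\int h(v,b_x)F(v+i\eta')\,dv,
\]
where $z_x$ is the variable being replaced and where, by the semigroup property,
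\begin{equation}\label{h}
h=\cC_{\eta-\eta'}\mu_\eta-\mu_{\eta'}=(k_\eta-g_\eta)-(k_{\eta'}-g_{\eta'})-(1-\cC_{\eta-\eta'})(k_\eta+g_{\eta'}).
\end{equation}

Separating the translations smaller and larger than $1$, one sees that
\[
\|(1-\cC_t)g\|_*\le Ct\log(1/t)\,(\|g\|_*+\|g'\|_*)
\]
for $g$ of bounded variation. So the last term of \eqref{h} is bounded, uniformly in $b$, by a function of norm at most $\eta^{3/2}$. For $t\in\{\eta,\eta'\}$, we also have $\|\bar g_t-g_t\|_*\le A\eta^{1+4\gamma}\log(1/\eta)$. Since $\Ga_x=\eta'\ge\eta^{1+\gamma}$, Lemma \ref{osc} shows that these terms contribute at most
\begin{equation}\label{err1}
A\eta^{3\gamma}\log^2(1/\eta)\ \Ga_x\,\E e_x .
\end{equation}
Under (P), nothing else remains. Under (G), we claim that, for $t\in\{\eta,\eta'\}$,
\begin{equation}\label{err2}
\Big|\E\int\big(k_t(v,b_x)-\bar g_t(v)\big)F(v+i\eta')\,dv\Big|\le\eta^{1/2}\sum_{y=x\text{ or }y\sim x}\Ga_y\,\E e_y .
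\end{equation}

In the term containing $k_t$, replace the density of each $V_y$, $y\sim x$, one at a time, by the density it would have if $b_x$ were multiplied by $\sqrt R$. Nothing changes if $\Ga_y=0$. Otherwise, by \eqref{k}, the difference of the two densities has integral zero and is at most $A\max(\Ga_y,\eta)^{9/10}/(1+v^2)$. By \eqref{k} and \eqref{nu}, the weight of the other variables is at most $A\eta^{9/10}$ times their law, because $k_t$ is supported in $|v|\le1$. So \eqref{osc1} at the site $y$ bounds the cost of this replacement by
\[
A\eta^{9/10}\max(\Ga_y,\eta)^{9/10}\log(1/\eta)\,\E e_y\le\eta^{1/2}\Ga_y\,\E e_y .
\]

After these replacements, take $(\sqrt R\,b_x,Rv)$ as new variables. By the definition of $k_t$ and the invariance of $F$ under \eqref{scal}, the term becomes exactly $\E\int\bar g_t(v)F(v+iR\eta')\,dv$.

It remains to lower the height from $R\eta'$ to $\eta'$. By Schur's formula, $e_x(v+iy)$ decreases in $y$, and $y^2e_x(v+iy)$ increases. So the cost is at most
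\[
At\,R^3\eta'\ \E\int_{-R}^Re_x(v+iR\eta')\,dv\ \le\ At\,R^{3+m/2}\,\eta'\,\E e_x .
\]
For the last inequality, undo the change of variables, note that the scaling \eqref{scal} with $s=\sqrt R$ divides $e_x$ by $R$, and use (G) and \eqref{nu}. This proves \eqref{err2}.

Sum \eqref{err1} and \eqref{err2} over $x\in B$. By the choice of $\eta_0$, the derivative of $\E F$ is at most $\frac12\eta^{2\gamma}\E\cH$ in absolute value. For $F=\cH$, this shows that $\E\cH\le2\E_{\eta,\eta'}\cH$ along the interpolation. Finally $\E_{\eta,\eta'}\cH\le\E_\eta\cH$, because $\cH$ is superharmonic and the Cauchy law is the harmonic measure of a half-plane. This proves (i).

(ii) If $F$ is superharmonic, then $\E_{\eta,\eta'}F\le\E_\eta F$ for the same reason. Apply (i) to $F$ and to $\cH$ along the sequence $\eta_1=\eta$, $\eta_{j+1}=\max(\eta_j^{1+\gamma},\eta')$, until it reaches $\eta'$. The sum of the $\eta_j^{2\gamma}$ is at most $2\eta^{2\gamma}\le\eta^\gamma/2$, which gives the result for $\eta'>0$. The case $\eta'=0$ follows from \eqref{k} and dominated convergence. \qed

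\section{Appendix: technical results}

The first lemma is a form of Wegner's estimate.

\begin{lem}\label{weg}
Suppose that, given all other variables, the $V_x$, $x\in U$, are independent with densities bounded by $C$. Then, conditionally on the other variables,
\[
\E\im G_{xx}\le C\quad(x\in U),\qquad \p(\|G_{UU}\|>\lambda)\le C|U|/\lambda\quad(\lambda>0).
\]
\end{lem}

\begin{proof}
By Schur's formula, $G_{xx}=-1/(V_x+\zeta)$, where $\im\zeta\ge0$ and $\zeta$ does not depend on $V_x$. So $\int\im G_{xx}\,dV_x\le\pi$.

Let $G'$ be obtained by adding an absorption $1/\lambda$ on $U$. Then $\|G_{UU}\|\le\|G'_{UU}\|(1+\|G_{UU}\|/\lambda)$. If $\|G_{UU}\|>\lambda$, we get $\|G'_{UU}\|\ge\lambda/2$, hence $\Tr\im G'_{UU}\ge\|G'_{UU}\|^2/\lambda\ge\lambda/4$. Markov's inequality concludes the proof.
\end{proof}

In the next two lemmas, $\eta\le\eta_0$ and $\rho=\eta^{-4}$, and the law is the one associated with $\Ga$.

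\begin{lem}\label{ct}
Let $s\ge\rho$ and suppose that $\Ga=\eta$ on $\La\cap\D(x,2s)$. Let $P^s$ refer to the system $\La\cap\D(x,s)$. Then $\sum_a|P_{xa}-P^s_{xa}|\le\epsilon_x(s)$, where $\E\,\epsilon_x(s)\le s^{-20}$. The same variable $\epsilon_x(s)$ works for all extended systems.
\end{lem}

\begin{proof}
Outside an event of probability $CW^2s^{-23}$, the off-diagonal entries in $\D(x,2s)$ are bounded by $s^{1/4}$. Conjugation by $e^{\alpha|\cdot-x|}$, with $\alpha=c\eta/(W^3s^{1/4})$, then changes the matrix of the disc by at most $\eta/2$ in norm. This is the Combes--Thomas argument. It shows that the column $\psi$ of index $x$ of the Green function of the disc satisfies $|\psi_y|\le2\eta^{-1}e^{-\alpha|x-y|}$.

Extend $\psi$ by zero. Then $G^{-1}\psi=\mathbf 1_x+\chi$, where $\|\chi\|\le s^{-30}$ and $\chi$ is supported where $\Ga=\eta$. Since $\|\Ga^{1/2}G\Ga^{1/2}\|\le1$, the rows of index $x$ of the two scattering matrices differ by at most $2\|\chi\|$ in norm. We take $\epsilon_x(s)=4s^{-30}$, except on the exceptional event, where we take $\epsilon_x(s)=2$.
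\end{proof}

\begin{lem}\label{conc}
\begin{itemize}
\item[(i)] If $\La$ is a square and $\Ga\equiv\eta$, then $\E\sum_aP_{xa}|x-a|^4\le C\rho^4$ for all $x$. For $\La$ large enough, $\big|2\E\cE(\ell)/|\La|-\sigma(\eta)\big|\le\eta$.
\item[(ii)] Let $r\ge\eta^{-20}$. Suppose that $\La\supset\{r<|x-x_0|\le6r\}$, and that $\Ga_x=\eta$ for $|x-x_0|>r$. Let $\phi$ be $1/r$-Lipschitz, with $|\phi|\le1$, constant on $\D(x_0,2r)\cup\{o\}$, and zero outside $\D(x_0,4r)$. Then
\[
\cE(\phi)\le C\sigma(\eta)+Z,\qquad Z\ge0,\quad\E Z\le C\eta,
\]
with the same $Z$ for the system and for all extended systems.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{ct}, the row $P_{x\cdot}$ has mass at most $\epsilon_x(s)$ outside $\D(x,s)$. Summing over $s=2^k\rho$ gives the first claim of (i). It also shows that, if $\D(x,\rho)\subset\La$, the second moment of the row differs from $m_x^\rho$ by at most $C\sum_ss^2\epsilon_x(s)$. This has mean at most $C\rho^{-18}$, and the second claim follows.

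For (ii), take $x_0=0$ and let $U=\{2r\le|x|\le5r\}$. If $\phi_a\neq\phi_b$, then either one of the two sites is in $U$, or one has norm larger than $5r$ and the other is in $\D(0,2r)\cup\{o\}$. Hence
\[
\cE(\phi)\le\frac C{r^2}\sum_{x\in U}\Big(m^\rho_x+\sum_{s=2^k\rho\le r/4}s^2\epsilon_x(s)\Big)+C\sum_{|x|>5r}\epsilon_x(|x|/4).
\]
The terms containing the $\epsilon_x$ have total mean at most $C\eta$. The $m_x^\rho$ are bounded by $\rho^2$, have a periodic law, and are independent at distance larger than $3\rho$. So $r^{-2}\sum_{x\in U}m_x^\rho$ has mean at most $C\sigma(\eta)$, and variance at most $C\rho^6/r^2\le C\eta^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan \emph{Scaling theory of localization: absence of quantum diffusion in two dimensions}, Phys. Rev. Lett. 42 (1979), 673--676.
\bibitem{AM} M. Aizenman, S. Molchanov \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.
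\bibitem{ASFH} M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark \emph{Finite-volume fractional-moment criteria for Anderson localization}, Comm. Math. Phys. 224 (2001), 219--253.
\bibitem{AW} M. Aizenman, S. Warzel \emph{Random Operators}, Graduate Studies in Mathematics 168, AMS (2015).
\bibitem{BGP} F. Benaych-Georges, S. P\'ech\'e \emph{Largest eigenvalues and eigenvectors of band or sparse random matrices}, arXiv:1309.4922.
\bibitem{Drogin} R. Drogin \emph{Localization of one-dimensional random band matrices}, arXiv:2508.05802.
\bibitem{DYYY} S. Dubova, K. Yang, H.-T. Yau, J. Yin \emph{Delocalization of two-dimensional random band matrices}, arXiv:2503.07606.
\bibitem{ER} L. Erd\H os, V. Riabov \emph{The zigzag strategy for random band matrices}, preprint (2025).
\bibitem{ESY} L. Erd\H os, B. Schlein, H.-T. Yau \emph{Semicircle law on short scales and delocalization of eigenvectors for Wigner random matrices}, Ann. Probab. 37 (2009), 815--852.
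\bibitem{FSPB} H. F\"orster, P. Samuelsson, S. Pilgram, M. B\"uttiker \emph{Voltage and dephasing probes: a full counting statistics discussion}, arXiv:cond-mat/0609544.
\bibitem{FM} Y. V. Fyodorov, A. D. Mirlin \emph{Scaling properties of localization in random band matrices: a $\sigma$-model approach}, Phys. Rev. Lett. 67 (1991), 2405--2409.
\bibitem{LY} X. Lai, F. Yang \emph{Localization lengths for two-dimensional random band matrices: exponential lower bounds}, arXiv:2609.24426.
\bibitem{OAI} OpenAI \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint (September 2026), github.com/openai/math.
\bibitem{PSSS} R. Peled, J. Schenker, M. Shamis, S. Sodin \emph{On the Wegner orbital model}, Int. Math. Res. Not. (2019), 1030--1058.
\bibitem{Schenker} J. Schenker \emph{Eigenvector localization for random band matrices with power law band width}, Comm. Math. Phys. 290 (2009), 1065--1097.
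\bibitem{Villani} C. Villani \emph{Hypocoercivity}, Mem. Amer. Math. Soc. 202 (2009), no. 950.
\bibitem{YY} H.-T. Yau, J. Yin \emph{Delocalization of one-dimensional random band matrices}, arXiv:2501.01718.
\end{thebibliography}

\end{document}
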